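\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Poisson level statistics for the open $q$-boson hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Berry-Tabor conjecture for generic Hamiltonians in the commuting hierarchy of the open $q$-boson system. These include arbitrarily small integrable perturbations of the nearest-neighbor chain by an exponentially decaying interaction that does not depend on the size of the system. In the thermodynamic limit, all level correlations and the distribution of the level spacings converge almost surely to those of a Poisson process. For a fixed number $n\geq 2$ of particles the Poisson law holds in probability, however fast the random couplings decay.
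\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
The $q$-boson system \cite{BB,BIK} is one of the simplest interacting lattice gases that can be solved by the Bethe Ansatz. Its eigenfunctions are Hall-Littlewood polynomials on a ring \cite{Ts,D1,Ko} and hyperoctahedral Hall-Littlewood polynomials on a segment \cite{DE}. Van Diejen, Emsiz and Zurri\'an \cite{DEZ} considered the open chain
\begin{equation}\label{H}
H=g_-[\mathcal N_0]_q+g_+[\mathcal N_m]_q+\sum_{0\leq l<m}\bigl(\beta_{l+1}^*\beta_l+\beta_l^*\beta_{l+1}\bigr),
\end{equation}
with the oscillator algebra deformed at the two ends by parameters $c_\pm$, and proved that its Bethe Ansatz is complete. All $\binom{n+m}{n}$ energy levels of $n$ particles are thus encoded in one explicit system of equations.

Completeness allows one to ask how these levels are distributed. Berry and Tabor \cite{BT} conjectured that the levels of a generic integrable system, seen on the scale of their mean spacing, form a Poisson process. For many-body systems this has become the standard numerical test of integrability \cite{PZ}; see \cite{SSY} for experiments with random combinations of commuting matrices and \cite{UKR} for a trace formula derived from the Bethe equations.

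The rigorous results concern a fixed number of degrees of freedom. Pair correlations are known for flat tori and related systems \cite{Sa,Ze,M2,EMM}, and finitely many higher correlations for tori of large dimension \cite{Va}. The full Poisson law was obtained by Sinai and Major \cite{Si,Ma} (see also \cite{Mi}) for lattice points near a random curve. Their curves are not twice differentiable, however, so they do not come from a smooth Hamiltonian (cf.\ \cite{M1}). We are not aware of a previous proof for any Bethe Ansatz solvable interacting chain in the thermodynamic limit, where the mean spacing is exponentially small in the length.

Our aim is to give such a proof. The Hamiltonian \eqref{H} is the first member $Q_1$ of a hierarchy of commuting local operators $Q_1,Q_2,\ldots$, where $Q_r$ has range at most $2r$. Consider
\begin{equation}\label{example}
H+\epsilon\sum_{r\geq 1}\gamma_r\,e^{-\kappa r}Q_r ,
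\end{equation}
where $\epsilon>0$ is arbitrary, $\kappa>0$ is a suitable constant, and the $\gamma_r$ are independent standard Gaussian numbers that are drawn once and used for all $n$ and $m$. This is a chain without disorder: its interaction decays exponentially and is translation invariant in the bulk. We show that for almost every $(\gamma_r)$, as $n,m\to\infty$ at positive density, all level correlations of \eqref{example} become Poissonian and the level spacings acquire the distribution $e^{-s}\,ds$. We also treat the semiclassical regime of Berry and Tabor, in which $n\geq2$ is fixed and $m\to\infty$. There the classical Hamiltonian may be taken real-analytic, or even entire. Some genericity is necessary (Remark \ref{generic:rem}), and we do not settle the question for the unperturbed operator $H$.

The idea of averaging over the Hamiltonian goes back to \cite{Si,Ma}. The separation of tuples of states into linearly independent and dependent ones is borrowed from the proofs of the local random energy model conjecture for spin glasses and number partitioning \cite{BK,BCMN}. In those problems the energies are explicit polynomials in the spins. Here they are known only implicitly, and the weights of the random couplings decay exponentially. The main step is to extract from the Bethe equations a quantitative linear independence of the joint eigenvalues of the $Q_r$, valid down to exponentially small scales.

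The paper is organized as follows. Section \ref{sec2} introduces the hierarchy and Section \ref{sec3} states the main results. In Section \ref{sec4} the density of states is computed from the counting function of the Bethe roots. Section \ref{sec5} establishes the linear independence just mentioned. The level correlations are then evaluated in the thermodynamic limit in Section \ref{sec6}, and at fixed particle number in Section \ref{sec7}. Two appendices verify that the operators $Q_r$ are self-adjoint and local.

\begin{note}
We write $N:=n+m$ and $D:=\binom{N}{n}$. The symbols $\mathsf P,\mathsf E$ refer to independent uniformly chosen Bethe states, whereas $\mathbb E$ is the expectation over the random couplings.
\end{note}

\section{The commuting hierarchy}\label{sec2}
Fix $q,a_\pm,\hat a_\pm\in(-1,1)$, and set $c_\pm=a_\pm\hat a_\pm$ and $g_\pm=a_\pm+\hat a_\pm$. The configurations of $n$ particles form the set
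\[
\Lambda_{n,m}:=\{\lambda\in\Z^n\mid m\geq\lambda_1\geq\cdots\geq\lambda_n\geq0\}
\]
of cardinality $D$. Let $\mathrm m_l=\mathrm m_l(\lambda)$ be the number of particles at the site $l$, and let $[k]_q:=(1-q^k)/(1-q)$. The $n$-particle Hilbert space consists of the functions on $\Lambda_{n,m}$, with the inner product given by the weights
\[
\Bigl((c_-;q)_{\mathrm m_0}(c_+;q)_{\mathrm m_m}\prod_{0\leq l\leq m}[\mathrm m_l]_q!\Bigr)^{-1}.
\]
The sum of these spaces over $n$ is a tensor product over the sites. The Hamiltonian \eqref{H} is the self-adjoint operator \cite[Prp.~2.1]{DEZ}
\begin{multline*}
(Hf)(\lambda)=\bigl(g_-[\mathrm m_0]_q+g_+[\mathrm m_m]_q\bigr)f(\lambda)
+\sum_{\lambda+e_j\in\Lambda_{n,m}}(1-c_-\delta_{\lambda_j,0}\,q^{\mathrm m_0-1})[\mathrm m_{\lambda_j}]_qf(\lambda+e_j)\\
+\sum_{\lambda-e_j\in\Lambda_{n,m}}(1-c_+\delta_{\lambda_j,m}\,q^{\mathrm m_m-1})[\mathrm m_{\lambda_j}]_qf(\lambda-e_j).
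\end{multline*}

The Bethe states are also labeled by $\mu\in\Lambda_{n,m}$. Their sets of quantum numbers
\[
I_\mu:=\{\mu_j+n+1-j\mid 1\leq j\leq n\}
\]
run through all $n$-element subsets of $\{1,\ldots,N\}$. The function
\[
v_a(\xi):=\int_0^\xi\frac{(1-a^2)\,du}{1-2a\cos u+a^2}=\xi+2\sum_{r\geq1}\frac{a^r}{r}\sin(r\xi)
\]
is increasing. With $v:=v_{a_-}+v_{\hat a_-}+v_{a_+}+v_{\hat a_+}$, the Bethe equations read
\begin{equation}\label{BE}
2m\xi_j+v(\xi_j)+\sum_{k\neq j}\bigl(v_q(\xi_j+\xi_k)+v_q(\xi_j-\xi_k)\bigr)=2\pi(\mu_j+n+1-j)
\end{equation}
for $j=1,\ldots,n$. We use the following facts from \cite[Thm.~3.1, Rems.~3.4--3.6]{DEZ}. The system \eqref{BE} has a unique real solution $\bxi_\mu$, which belongs to
\[
\A:=\{\bxi\in\R^n\mid \pi>\xi_1>\cdots>\xi_n>0\}.
\]
The hyperoctahedral Hall-Littlewood function
\begin{equation}\label{psi}
\psi_\mu(\lambda):=\sum_{w}\mathrm C(w\bxi_\mu)\,e^{i\langle w\bxi_\mu,\lambda\rangle},
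\end{equation}
where $w$ runs through the signed permutations and
\[
\mathrm C(\bxi):=\prod_j\frac{(1-a_-e^{-i\xi_j})(1-\hat a_-e^{-i\xi_j})}{1-e^{-2i\xi_j}}\prod_{j<k}\prod_\pm\frac{1-qe^{-i(\xi_j\pm\xi_k)}}{1-e^{-i(\xi_j\pm\xi_k)}},
\]
is a nonzero eigenfunction of $H$. Its eigenvalue is $p_1(\mu)$, where
\[
p_r(\mu):=\sum_{1\leq j\leq n}2\cos(r\xi_{\mu,j})\qquad(r\geq0).
\]
Both $\bxi_\mu$ and $\psi_\mu$ are real-analytic in the five parameters.

The next statement was proved for $\hat a_\pm=0$ in \cite{DE} and anticipated in general in \cite[Rem.~3.3]{DEZ} (see \cite{D2} for recent work on norm formulas). It serves here only as a tool, and a short proof is included in Appendix \ref{appA}.

\begin{lemma}[Orthogonality]\label{orth:lem}
The functions $\psi_\mu$, $\mu\in\Lambda_{n,m}$, form an orthogonal basis.
\end{lemma}

We can therefore define commuting self-adjoint operators $Q_r$ by $Q_r\psi_\mu=p_r(\mu)\psi_\mu$. They are the power sums associated with the quantum integrals of \cite[Sec.~8]{DEZ}, and $Q_1=H$. Let $\mathcal N_X$ be the number of particles in a set of sites $X$. The following is proved in Appendix \ref{appB}.

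\begin{proposition}[Locality]\label{local:prp}
One has $Q_r=\sum_X\Phi_r(X)$, where $X$ runs through the intervals in $\{0,\ldots,m\}$ and $\Phi_r(X)$ is a symmetric particle-conserving operator acting on the sites of $X$. Moreover:
\begin{itemize}
\item[(i)] $\Phi_r(X)=0$ if the diameter of $X$ exceeds $2r$;
\item[(ii)] $\pm\Phi_r(X)\leq 8\,\mathcal N_X$;
\item[(iii)] if $\dist(X,\{0,m\})\geq r$, then $\Phi_r(X)$ is the translate of an operator that depends only on $q$, $r$ and $|X|$.
\end{itemize}
\end{proposition}

For a summable real sequence $\bt=(t_r)_{r\geq 1}$, the Hamiltonian
\[
H(\bt):=\sum_{r\geq1}t_rQ_r
\]
has the $n$-particle eigenvalues
\begin{equation}\label{E}
E_\mu=\sum_{r\geq1}t_rp_r(\mu)=\sum_{1\leq j\leq n}\varepsilon(\xi_{\mu,j}),\qquad \varepsilon(\xi):=2\sum_{r\geq1}t_r\cos(r\xi).
\end{equation}
The bound (ii) does not grow with $r$. Hence, if $t_r$ decays exponentially at any rate, then so does the interaction in $H(\bt)$, and it is translation invariant up to terms that decay exponentially away from the two ends.

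\section{Main result: Poisson statistics}\label{sec3}
From now on $t_1,t_2,\ldots$ are independent Gaussian variables with means $\bar t_r$ and standard deviations $\sigma_r$ such that
\begin{equation}\label{weights}
\sigma_r>0\quad(r\geq1),\qquad\sum_{r\geq1}r^3\bigl(|\bar t_r|+\sigma_r\bigr)<\infty .
\end{equation}
Thus $\sum r^3|t_r|<\infty$ almost surely. The Hamiltonian \eqref{example} corresponds to $\bar t_r=\delta_{r,1}$ and $\sigma_r=\epsilon e^{-\kappa r}$.

Given real numbers $x_\mu$, $\mu\in\Lambda_{n,m}$, we magnify them around a point $x\in\R$:
\[
\Xi_x:=\sum_\mu\delta_{D(x_\mu-x)} .
\]

\begin{definition}\label{poisson:def}
Along a sequence of pairs $(n,m)$, the levels $x_\mu$ are \emph{Poissonian} with probability density $\varrho$ if the following holds for every $M>0$. When $x$ is uniformly distributed on $[-M,M]$, the pair $(x,\Xi_x)$ converges in law to $(x,\Pi)$, where $\Pi$ is, given $x$, a Poisson process on $\R$ of intensity $\varrho(x)$.
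\end{definition}

In this definition the Hamiltonian is fixed, and only the point of observation is random.

\begin{theorem}[Thermodynamic Limit]\label{thermo:thm}
For each $\delta\in(0,\frac12)$ there is a $\kappa>0$, depending only on $\delta,q,a_\pm,\hat a_\pm$, with the following property. If $\inf_r\sigma_re^{\kappa r}>0$, then for almost every $\bt$ and along every sequence with $N\to\infty$ and $n/N\to\nu\in(\delta,1-\delta)$, the levels $x_\mu=E_\mu/\sqrt N$ of $H(\bt)$ are Poissonian. The density $\varrho$ is the centered Gaussian of variance
\begin{equation}\label{variance}
2\nu(1-\nu)\sum_{r\geq1}\frac{t_r^2}{(1-\nu q^r)^2}.
\end{equation}
Moreover, all correlation functions converge: for $k\geq1$ and $F\in C_c(\R^{1+k})$,
\begin{equation}\label{correlations}
\int_\R\sum_{\substack{\mu_1,\ldots,\mu_k\\ \mathrm{distinct}}}F\bigl(x,D(x_{\mu_1}-x),\ldots,D(x_{\mu_k}-x)\bigr)\,dx\longrightarrow\int_{\R^{1+k}}F(x,\mathbf u)\,\varrho(x)^k\,dx\,d\mathbf u .
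\end{equation}
\end{theorem}

Here and below, the symbols $\mu_1,\mu_2,\ldots$ denote states rather than the parts of one state.

\begin{theorem}[Semiclassical Limit]\label{few:thm}
Fix $n\geq2$ and assume only \eqref{weights}. Let $\varrho$ be the density of $\varepsilon(\theta_1)+\cdots+\varepsilon(\theta_n)$, where the $\theta_j$ are independent and uniform on $[0,\pi]$. As $m\to\infty$, the levels $x_\mu=E_\mu$ of $H(\bt)$ are Poissonian with density $\varrho$ in probability. That is, every sequence $m\to\infty$ has a subsequence along which they are Poissonian for almost every $\bt$.
\end{theorem}

Order the levels as $x_{(1)}\leq\cdots\leq x_{(D)}$, and define the unfolded spacings by $s_i:=D\varrho(x_{(i)})(x_{(i+1)}-x_{(i)})$.

\begin{corollary}[Level Spacings]\label{spacing:cor}
For each $l\geq1$, the empirical distribution of the vectors $(s_i,\ldots,s_{i+l-1})$ converges to the law of $l$ independent standard exponential variables. In particular,
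\[
\frac1D\,\#\{i\mid s_i>s\}\longrightarrow e^{-s}\qquad(s\geq0).
\]
The convergence is almost sure in the setting of Theorem \ref{thermo:thm}, and holds in probability in that of Theorem \ref{few:thm}.
\end{corollary}

\begin{proof}
Let $U\subset\R^l$ be open, with probability $\pi(U)$ under the asserted limit. The number of indices $i$ with $(s_i,\ldots,s_{i+l-1})\in U$, divided by $D$, equals
\[
\int_\R\#\{i\mid 0<D(x_{(i)}-x)<1,\ (s_i,\ldots,s_{i+l-1})\in U\}\,dx .
\]
In both settings $\varrho$ is continuous outside a finite set (cf.\ Subsection \ref{few-density}). By Definition \ref{poisson:def} and Fatou's lemma, the lower limit of the integral is at least $\pi(U)\int_{-M}^M\varrho$. Let $M\to\infty$ and apply the portmanteau theorem.
\end{proof}

\begin{remark}\label{generic:rem}
Exceptional couplings exist. When all five parameters vanish, the levels of $H$ are $\sum_{i\in I_\mu}2\cos\frac{\pi i}{N+1}$. The terms $i$ and $N+1-i$ cancel, so there are at most $3^{N/2}$ distinct levels. At $\nu=\frac12$ almost all spacings are then zero.
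\end{remark}

\begin{remark}
Any Hermitian matrix can be given Poisson statistics by moving its $D$ eigenvalues independently. The content of Theorem \ref{thermo:thm} is that one short-range interaction does this for all system sizes at once. The proof uses the randomness of only $O(N)$ of the couplings, whereas $D$ grows exponentially in $N$.
\end{remark}

\section{Counting function and density of states}\label{sec4}
Assume that $m\geq\delta N$ and that $N$ is large. In Sections \ref{sec4} and \ref{sec5}, the positive constants $c,C$ depend only on $\delta$ and the five parameters, while $c_k,C_k$ may also depend on $k$.

\subsection{Counting function}
Following Yang and Yang \cite{YY}, we associate with each state the function
\[
z_\mu(\xi):=\frac1{2\pi}\Bigl(2m\xi+v(\xi)-v_q(2\xi)+\sum_{1\leq k\leq n}\bigl(v_q(\xi+\xi_{\mu,k})+v_q(\xi-\xi_{\mu,k})\bigr)\Bigr).
\]
It satisfies
\begin{equation}\label{slope}
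cN\leq z_\mu'\leq CN,\qquad z_\mu(0)=0,\qquad z_\mu(\pi)=N+1,
\end{equation}
and Eq.~\eqref{BE} says that the roots of $\mu$ are the points $z_\mu^{-1}(i)$, $i\in I_\mu$. The Fourier series of $v_q$ gives
\begin{equation}\label{fourier}
z_\mu(\xi)=\frac{N+1}{\pi}\,\xi+w(\xi)+\frac1\pi\sum_{r\geq1}\frac{q^r}{r}\,p_r(\mu)\sin(r\xi),
\end{equation}
where $w$ is a smooth periodic function that is independent of $\mu$, $n$ and $m$.

We call the $2n$ points $\pm\xi_{\mu,j}\in\R/2\pi\Z$ the \emph{atoms} of $\mu$.

\begin{lemma}[Separation]\label{sep:lem}
There is a constant $d>0$ such that:
\begin{itemize}
\item[(i)] the atoms of any state are more than $2d/N$ apart;
\item[(ii)] if $\mu\neq\mu'$, then $|\bxi_\mu-\bxi_{\mu'}|_\infty\geq d/N$, and some root of $\mu$ has distance at least $d/N$ from all atoms of $\mu'$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Eq.~\eqref{slope}. The left-hand side of Eq.~\eqref{BE} is $CN$-Lipschitz in the maximum norm, and for distinct states some right-hand sides differ by at least $2\pi$. This gives the first claim of (ii). If every root of $\mu$ were closer than $d/N$ to an atom of $\mu'$, then it would be that close to a root of $\mu'$. By (i) this matching would be strictly increasing, contradicting the first claim.
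\end{proof}

\subsection{Density of states}
In the rest of this section, and in Sections \ref{sec5} and \ref{sec6}, we assume that $\delta\leq n/N\leq1-\delta$. Let $\nu_N:=n/(N+1)$ and
\[
\omega_\mu(y):=\#\{i\in I_\mu\mid i\leq y\}-\nu_Ny,\qquad\Omega_\mu:=1+\sup_{0\leq y\leq N+1}|\omega_\mu(y)|.
\]
For a uniform state, $\bigl(\#(I_\mu\cap[1,j])-jn/N\bigr)/(N-j)$ is a martingale in $j$ with increments $O(1/N)$ for $j\leq N/2$. Azuma's maximal inequality and the symmetry $i\mapsto N+1-i$ yield
\begin{equation}\label{tail}
\mathsf P\bigl(\Omega_\mu>y\sqrt N\bigr)\leq Ce^{-cy^2}\qquad(y>0).
\end{equation}

\begin{proposition}[Linearization]\label{linear:prp}
For all $\mu$ and $r\geq1$ one has
\begin{subequations}
\begin{gather}
|p_r(\mu)|\leq Cr\,\Omega_\mu,\label{apriori}\\
\Bigl|(1-\nu_Nq^r)\,p_r(\mu)-\sum_{i\in I_\mu}2\cos\frac{\pi ri}{N+1}\Bigr|\leq Cr^2\Bigl(1+\frac{\Omega_\mu^2}{N}\Bigr).\label{linear}
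\end{gather}
\end{subequations}
\end{proposition}

\begin{proof}
The number of roots in $[0,\xi]$ is $\nu_Nz_\mu(\xi)+\omega_\mu(z_\mu(\xi))$. Integrate $2\cos(r\xi)$ against this distribution function. For the first term use Eq.~\eqref{fourier}, and for the second integrate by parts, noting that $\omega_\mu(0)=\omega_\mu(N+1)=0$. The result is
\[
(1-\nu_Nq^r)\,p_r(\mu)=2r\int_0^\pi\omega_\mu(z_\mu(\xi))\sin(r\xi)\,d\xi+2\nu_N\int_0^\pi w'(\xi)\cos(r\xi)\,d\xi ,
\]
which implies \eqref{apriori}. By Eqs.~\eqref{slope}, \eqref{fourier} and \eqref{apriori}, the map $\theta=\pi z_\mu(\xi)/(N+1)$ and its inverse differ from the identity by $O(\Omega_\mu/N)$ in the $C^1$ norm. The first term on the right is therefore
\[
2r\int_0^\pi\omega_\mu\Bigl(\frac{N+1}{\pi}\theta\Bigr)\sin(r\theta)\,d\theta+O(r^2\Omega_\mu^2/N).
\]
Integrating by parts once more gives \eqref{linear}.
\end{proof}

\begin{corollary}[Gaussian Density of States]\label{dos:cor}
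Let $\bt\neq0$ with $\sum r^2|t_r|<\infty$. The distribution function of $E_\mu/\sqrt N$ under $\mathsf P$ differs uniformly by $O_\bt(N^{-1/3})$ from that of the centered Gaussian of variance \eqref{variance} with $\nu=\nu_N$.
\end{corollary}

\begin{proof}
Let $\tilde\varepsilon(\theta):=2\sum_rt_r(1-\nu_Nq^r)^{-1}\cos(r\theta)$. By Eqs.~\eqref{tail} and \eqref{linear},
\[
E_\mu=\sum_{i\in I_\mu}\tilde\varepsilon\Bigl(\frac{\pi i}{N+1}\Bigr)+O_\bt(N^{1/6})
\]
outside an event of probability $C\exp(-cN^{1/6})$. The sum is over a sample without replacement from a bounded population, with mean $O_\bt(1/N)$ and variance $2\sum_rt_r^2(1-\nu_Nq^r)^{-2}+O_\bt(1/N)$. For a centered population $y_1,\ldots,y_N$ and $\delta\leq n/N\leq1-\delta$, the error in the normal approximation of such a sum is at most $C\sum|y_i|^3/(\sum y_i^2)^{3/2}$ \cite{Ho}. Here this is $O_\bt(N^{-1/2})$.
\end{proof}

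\section{Linear independence of the joint eigenvalues}\label{sec5}
\subsection{Anticoncentration and rigidity}
Let $\bp^K(\mu):=(p_1(\mu),\ldots,p_K(\mu))\in\R^K$, and let $\dist_\infty$ be the distance in the maximum norm. The first proposition says that this vector is rarely close to a given subspace. It is essential that the exponent $c_0$ does not depend on the dimension of the subspace.

\begin{proposition}[Anticoncentration]\label{anti:prp}
There is a constant $c_0>0$ such that for all $k\geq0$, all $1\leq K\leq N$, and every subspace $V\subset\R^K$ of dimension at most $k$,
\[
\mathsf P\bigl(\dist_\infty(\bp^K(\mu),V)\leq\sqrt N K^{-2}\bigr)\leq C_ke^{-c_0K}.
\]
\end{proposition}

The second proposition takes over when $K$ is large enough to resolve individual roots.

\begin{proposition}[Rigidity]\label{rigid:prp}
There is an integer $L\geq1$, depending only on $\delta$ and the five parameters, with the following property. Put $K=LN$, and call $\mu$ \emph{close} to $V\subset\R^K$ if $\dist_\infty(\bp^K(\mu),V)\leq1/N$. Then for each $k\geq0$ and all large $N$:
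\begin{itemize}
\item[(i)] at most $C_k$ states are close to a given subspace of dimension at most $k$;
\item[(ii)] outside an exceptional set of $k$-tuples $(\mu_1,\ldots,\mu_k)$ of probability at most $C_ke^{-c_kN}$, the only states close to the span of $\bp^K(\mu_1),\ldots,\bp^K(\mu_k)$ are $\mu_1,\ldots,\mu_k$.
\end{itemize}
\end{proposition}

Both proofs use the following observation. The set $I_\mu$ is obtained by selecting each $i\in\{1,\ldots,N\}$ independently with probability $n/N$, and then conditioning on the cardinality. The conditioning increases probabilities by a factor of at most $N+1$.

\subsection{Proof of Proposition \ref{anti:prp}}
We may assume that $K$ exceeds a large constant. By Eq.~\eqref{tail}, we may also discard the states with $\Omega_\mu>K\sqrt N$. The remaining states satisfy $|\bp^K(\mu)|_\infty\leq CK^2\sqrt N$. Those in the event under consideration are therefore covered by $(CK^4)^k$ cubes of radius $2\sqrt NK^{-2}$. It suffices to show that the remaining states in one such cube have probability at most $Ce^{-cK}$.

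Fix one of these states $\mu'$, and put $\theta_i:=z_{\mu'}^{-1}(i)$ for $i=1,\ldots,N$. For any other such state $\mu$, Eqs.~\eqref{fourier} and \eqref{apriori} give
\[
\|z_\mu-z_{\mu'}\|_\infty\leq C\sqrt N\bigl(K^{-2}+K|q|^K\bigr)\leq C\sqrt NK^{-2}.
\]
By Eq.~\eqref{slope}, the root $z_\mu^{-1}(i)$ is then within $CN^{-1/2}K^{-2}$ of $\theta_i$. Hence, with $\mathbf e_i:=(\cos r\theta_i)_{1\leq r\leq K}$, we have in the Euclidean norm
\begin{equation}\label{frozen}
\Bigl|\sum_{i\in I_\mu}2\mathbf e_i-\bp^K(\mu')\Bigr|\leq C\sqrt{N/K}.
\end{equation}
This condition is linear in the indicator function of $I_\mu$.

Pair $i$ with $i':=i+\lfloor N/2\rfloor$ for $1\leq i\leq\lfloor N/2\rfloor$, and call a pair \emph{mixed} if exactly one of its members lies in $I_\mu$. By Chernoff's bound there are at least $cN$ mixed pairs, except with probability $Ce^{-cN}$. Condition on such a set of mixed pairs and on the rest of $I_\mu$. The sum in Eq.~\eqref{frozen} then equals a constant vector plus $A\mathbf s$, where $\mathbf s$ is a vector of independent uniform signs and $A$ has a column $\mathbf e_i-\mathbf e_{i'}$ for each mixed pair.

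The points $\theta_i$ are $c/N$ apart, so the large sieve inequality \cite{Mo} gives $|\sum_iy_i\mathbf e_i|^2\leq(K+CN)\sum_iy_i^2$. Thus $\|A\|^2\leq CN$. Next, $|\mathbf e_i|^2\geq cK$ because $\cos^2\theta+\cos^22\theta\geq\frac14$. Also $\langle\mathbf e_i,\mathbf e_{i'}\rangle=O(1)$, because $\theta_{i'}\pm\theta_i\in[c,2\pi-c]$. For large $K$ the Hilbert-Schmidt norm therefore satisfies $\|A\|_{\mathrm{HS}}^2\geq cNK$. The small ball inequality \cite[Cor.~2.4]{RV} states that, for any $\mathbf y$,
\[
\mathrm{Prob}\bigl(|A\mathbf s-\mathbf y|<\tfrac12\|A\|_{\mathrm{HS}}\bigr)\leq2\exp\bigl(-c\|A\|_{\mathrm{HS}}^2/\|A\|^2\bigr).
\]
So \eqref{frozen} has probability at most $Ce^{-cK}+Ce^{-cN}$, as required.\qed

\subsection{Proof of Proposition \ref{rigid:prp}}
Take an integer $L\geq11/d$, with $d$ as in Lemma \ref{sep:lem}. We smooth the atoms with the normalized Fej\'er kernel:
\[
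G_\mu(\theta):=\frac1{K+1}\sum_{|r|\leq K}\Bigl(1-\frac{|r|}{K+1}\Bigr)p_{|r|}(\mu)\,e^{ir\theta}
=\sum_{\text{atoms }\xi}\biggl(\frac{\sin\frac{(K+1)(\theta-\xi)}2}{(K+1)\sin\frac{\theta-\xi}2}\biggr)^2 .
\]
Say that $\theta$ is \emph{$T$-far} from $\mu$ if its distance to all atoms of $\mu$ is at least $Td/N$. An atom at distance $y$ contributes at most $\min(1,\pi^2/(Ky)^2)$. By Lemma \ref{sep:lem}(i), for $T\geq1$,
\begin{equation}\label{G}
0\leq G_\mu\leq\tfrac54,\qquad G_\mu\geq1\ \text{at the atoms},\qquad G_\mu\leq\tfrac1{4T}\ \text{at $T$-far points}.
\end{equation}
Lemma \ref{sep:lem}(ii) now shows that
\begin{equation}\label{Gsep}
\|G_\mu-G_{\mu'}\|_\infty\geq\tfrac34\qquad(\mu\neq\mu').
\end{equation}
If $\mu$ is close to $V$, then $G_\mu$ lies within $1/N$ of a fixed space of functions of dimension at most $k+1$. Part (i) follows from Eqs.~\eqref{G} and \eqref{Gsep} by comparing volumes. For part (ii), fix $T$ large in terms of $k$.

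\smallskip\noindent\emph{Step 1.} Outside an event of probability $C_ke^{-c_kN}$, there exist points $\theta_0,\theta_1,\ldots,\theta_k$ such that $\theta_i$ is $2T$-far from $\mu_l$ for all $l\neq i$, and $\theta_i$ is a root of $\mu_i$ when $i\geq1$.

By Eq.~\eqref{fourier} and the bound $|p_r|\leq2N$, the function $z_\mu$ is determined up to an error $1$ by the values of $p_r$, $r\leq C\log N$, rounded to a fixed accuracy. The counting functions thus contain a $1$-net of cardinality $\exp(C\log^2N)$. Fix members $\hat z_1,\ldots,\hat z_k$ of this net and an index $i\in\{0,\ldots,k\}$. Divide $[0,\pi)$ into $\lfloor N/S\rfloor$ equal intervals, with $S$ a constant that is large in terms of $T$. Call such an interval $W$ \emph{favorable} if
\begin{itemize}
\item $I_{\mu_l}\cap\hat z_l(W)=\emptyset$ for all $l\neq i$, and
\item when $i\geq1$, the set $I_{\mu_i}$ contains the integer part of the value of $\hat z_i$ at the midpoint of $W$.
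\end{itemize}
Before conditioning on the cardinalities, these events are independent for different $W$, and each has probability at least $c_k$ by Eq.~\eqref{slope}. So there is no favorable interval with probability at most $C_k(N+1)^ke^{-c_kN}$. Take the union over $i$ and over the net. Outside this union, choose $\hat z_l$ within $1$ of $z_{\mu_l}$ for every $l$. The roots of $\mu_l$ are then within $C/N$ of the points $\hat z_l^{-1}(I_{\mu_l})$, so a favorable interval provides $\theta_i$ near its midpoint.

\smallskip\noindent\emph{Step 2.} Suppose that these points exist and that $|\bp^K(\mu)-\sum_i\alpha_i\bp^K(\mu_i)|_\infty\leq1/N$. Then
\begin{equation}\label{Grel}
\Bigl\|G_\mu-\sum_{i}\alpha_iG_{\mu_i}-\gamma\Bigr\|_\infty\leq\frac1N,\qquad\gamma:=\frac{2n}{K+1}\Bigl(1-\sum_i\alpha_i\Bigr).
\end{equation}
By Eq.~\eqref{G}, the function $G_\mu$ drops from at least $1$ at an atom to at most $\frac14$ at distance $d/N$ from it. This excludes \eqref{Grel} for $k=0$, so let $k\geq1$. Subtracting the values at $\theta_i$ and $\theta_0$ gives
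\[
|\alpha_i|\leq\frac54+\frac{k}{2T}\max_l|\alpha_l|+\frac2N,
\]
whence $|\alpha_i|\leq3$. Let $W_i$ be the arc of radius $Td/N$ around $\theta_i$, and let $\tau:=k/T$. For large $N$ we obtain
\[
|G_\mu-\gamma|\leq\tau\ \text{ on }W_0,\qquad|G_\mu-\alpha_iG_{\mu_i}-\gamma|\leq\tau\ \text{ on }W_i\quad(i\geq1).
\]

Since $G_\mu$ is almost constant on $W_0$, the point $\theta_0$ is $T/2$-far from $\mu$. Hence $|\gamma|\leq2\tau$, and so $\sum_i\alpha_i=1+O(\tau)$. For $i\geq1$ there are two possibilities. If $\theta_i$ is $T/2$-far from $\mu$, then evaluation at $\theta_i$ gives $|\alpha_i|\leq4\tau$. Otherwise $W_i$ contains an atom of $\mu$, and evaluation there gives $\alpha_i\geq\frac45(1-3\tau)$. For $T$ large the second possibility must occur for exactly one $i$, and then $\alpha_i=1+O(k\tau)$. Eq.~\eqref{Grel} now yields $\|G_\mu-G_{\mu_i}\|_\infty<\frac34$, so $\mu=\mu_i$ by Eq.~\eqref{Gsep}.\qed

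\section{Level correlations in the thermodynamic limit}\label{sec6}
We compare the correlations on the scale $1/D$ with those on a much coarser scale $h$, which is accessible through Corollary \ref{dos:cor}. From here on, the constants $c,C$ may also depend on $k$, on $(\sigma_r)$ and on the test functions.

\subsection{Comparison of scales}
Fix $g\in C_c(\R)$ and $f_1,\ldots,f_k\in C_c^1(\R)$, and write $f^h(u):=h^{-1}f(u/h)$. For $1/D\leq h\leq1$ put
\begin{equation}\label{Psi}
\Psi(\mathbf u):=\prod_{1\leq i\leq k}f_i^{1/D}(u_i)-\prod_{1\leq i\leq k}f_i^h(u_i).
\end{equation}
This function has integral zero, bounded $L^1$ norm, and support in a ball of radius $Ch$.

\begin{lemma}[Cancellation]\label{cancel:lem}
Let $Y_1,\ldots,Y_P\in\R^k$ be jointly Gaussian, with arbitrary means and joint covariance matrix $\Gamma\geq c\eta^2$. Then
\[
\Bigl|\mathbb E\prod_{1\leq j\leq P}\Psi(Y_j)\Bigr|\leq C_P\,(h/\eta)^P(\det\Gamma)^{-1/2}.
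\]
\end{lemma}

\begin{proof}
Since $\int\Psi=0$, we may replace the joint density by its mixed difference, obtained by subtracting the value at $Y_j=0$ successively for $j=1,\ldots,P$. On the support of the integrand, this difference is at most $(Ch)^P$ times the supremum of the derivatives of order $P$. Those derivatives are bounded by $C_P\eta^{-P}(\det\Gamma)^{-1/2}$.
\end{proof}

\subsection{Gram determinants}
With $c_0$ and $L$ as in Section \ref{sec5}, we set
\[
\boxed{\kappa:=\frac{c_0}{100L}}\qquad\text{and}\qquad\eta_*:=e^{-2\kappa LN},
\]
and we assume that $\inf_r\sigma_re^{\kappa r}>0$. The levels $x_\mu=E_\mu/\sqrt N$ are jointly Gaussian. Their covariances are the inner products of the vectors
\[
X_\mu:=\bigl(\sigma_rp_r(\mu)/\sqrt N\bigr)_{r\geq1}\in\ell^2 .
\]

Let $V$ be spanned by a bounded number of these vectors. If $\dist(X_\mu,V)\leq e^{-2\kappa K}$, then $\bp^K(\mu)$ lies within $C\sqrt Ne^{-\kappa K}$ of the corresponding span in $\R^K$. Taking $K=LN$, we see that for large $N$ the inequality $\dist(X_\mu,V)\leq\eta_*$ implies closeness in the sense of Proposition \ref{rigid:prp}. Taking instead $K=\lfloor\log(1/\eta)/(2\kappa L)\rfloor$ in Proposition \ref{anti:prp}, we find
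\begin{equation}\label{smallball}
\mathsf P\bigl(\dist(X_\mu,V)\leq\eta\bigr)\leq C\eta^{50}\qquad(\eta_*\leq\eta\leq1),
\end{equation}
where bounded values of $K$ are absorbed into the constant.

Call an ordered tuple of states \emph{free} if each of its vectors has distance greater than $\eta_*$ from the span of the preceding ones. The determinant of its Gram matrix $\Gamma$ is the product of the squares of these distances. Averaging over one state at a time with the aid of Eq.~\eqref{smallball}, we get for tuples of bounded length
\begin{equation}\label{gram}
\mathsf E\bigl[(\det\Gamma)^{-1}\mathbf 1_{\text{free}}\bigr]\leq C.
\end{equation}

\begin{proposition}[Moment Estimate]\label{moment:prp}
Let $h=N^{-1/4}$ and
\[
R:=D^{-k}\sum_{\substack{\mu_1,\ldots,\mu_k\\ \mathrm{distinct}}}\int g(y)\,\Psi(x_{\mu_1}-y,\ldots,x_{\mu_k}-y)\,dy .
\]
Then $\mathbb E R^{24}\leq CN^{-3}$.
\end{proposition}

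\begin{proof}
Expand $R^{24}$ as an integral over $y_1,\ldots,y_{24}$ and a sum over tuples of $24k$ states, with a factor $D^{-1}$ for each state. A tuple consists of $24$ blocks, and the states within a block are distinct. Let $\eta:=N^{-1/8}$, and call a tuple \emph{regular} if each of its vectors has distance greater than $\eta$ from the span of all the others.

The trace of $\Gamma^{-1}$ is the sum of the inverse squares of these distances, so a regular tuple has $\Gamma\geq c\eta^2$. By Lemma \ref{cancel:lem} and Eq.~\eqref{gram}, the regular tuples contribute at most $C(h/\eta)^{24}=CN^{-3}$.

For the other tuples we bound the two terms of $\Psi$ separately. This assigns a scale $h_j\in\{1/D,h\}$ to the $j$th block, and a factor
\begin{equation}\label{factor}
Ch_j^{-1}\,\mathbf 1\{|x_\mu-y_j|\leq Ch_j\}
\end{equation}
to each state $\mu$ in that block. By symmetry we may assume that $h_1\leq\cdots\leq h_{24}$. Go through the $24k$ positions in order, and \emph{keep} a position if its vector has distance greater than $\eta_*$ from the span of those kept before. We treat each possible set of kept positions separately. The kept states form a free tuple, with Gram matrix $\Gamma'$, say. The expectation of the product of their factors \eqref{factor} is at most $C(\det\Gamma')^{-1/2}$.

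Suppose first that all positions are kept. Irregular tuples have probability at most $C\eta^{50}$ by Eq.~\eqref{smallball}. By Eq.~\eqref{gram} and the Cauchy-Schwarz inequality, they contribute at most $C\eta^{25}\leq CN^{-3}$.

Suppose next that some positions are dropped. Given the kept states, Proposition \ref{rigid:prp}(i) leaves a bounded number of choices for the dropped states. The factor \eqref{factor} of a dropped state is at most $CD$, which is compensated by its normalization $D^{-1}$. The kept tuples that are exceptional in the sense of Proposition \ref{rigid:prp}(ii) therefore contribute at most $Ce^{-cN}$, again by Eq.~\eqref{gram} and Cauchy-Schwarz.

If the kept tuple is not exceptional, then every dropped state equals a kept state. Consider one dropped state, in the $j$th block. The kept copy comes earlier, since otherwise it would have been dropped as well. It thus lies in a block $j'<j$, and the two factors force $|y_j-y_{j'}|\leq Ch_j$. The integral over $y_j$ then cancels the factor $h_j^{-1}$ of this dropped state, and its normalization $D^{-1}$ is left over. These tuples contribute at most $C/D$.
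\end{proof}

\subsection{Proof of Theorem \ref{thermo:thm}}
There are at most $N$ pairs $(n,m)$ with $n+m=N$. Proposition \ref{moment:prp} hence shows that $\sum_{n,m}R^{24}$ has finite expectation, the sum being over all large $N$ and $\delta\leq n/N\leq1-\delta$. So almost surely $R\to0$ along every sequence as in the theorem.

For $h=N^{-1/4}$, Corollary \ref{dos:cor} and an integration by parts give
\[
\frac1D\sum_\mu f_i^h(x_\mu-y)\longrightarrow\varrho(y)\int f_i
\]
uniformly in $y$, because $N^{-1/3}/h\to0$. In the product of these $k$ sums, the terms with a repeated state contribute $O(h^{-k}/D)$. Together with $R\to0$, this proves Eq.~\eqref{correlations} almost surely for $F=g\otimes f_1\otimes\cdots\otimes f_k$. Countably many such products suffice to test the vague convergence of positive measures. Hence, almost surely, Eq.~\eqref{correlations} holds for all $k$ and $F$.

For such a $\bt$, the number of points of $\Xi_x$ in a bounded interval has bounded moments of all orders. The laws of $(x,\Xi_x)$ are therefore tight, and moments pass to the limit. Given $x$, any limit has the factorial moment measures $\varrho(x)^kd\mathbf u$, and these determine the Poisson process.\qed

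\section{Level correlations at fixed particle number}\label{sec7}
Now let $n\geq2$ be fixed, so that $D\asymp N^n$. The estimate \eqref{smallball} is no longer available. Instead we compute moments for states whose roots are well separated, and use a pair estimate to show that the other tuples do not affect the limiting law.

\subsection{Density of states}\label{few-density}
By Eq.~\eqref{fourier}, the roots of $\mu$ are $\pi i/(N+1)+O(1/N)$ with $i\in I_\mu$. The points $\bxi_\mu$ thus become equidistributed in $\A$. They are $d/N$ apart and $n\geq2$, so
\begin{equation}\label{packing}
\frac1D\sum_{\mu':\ 0<|\bxi_\mu-\bxi_{\mu'}|_\infty\leq\eta}\frac1{|\bxi_\mu-\bxi_{\mu'}|_\infty}\leq C\eta\qquad(\eta>0).
\end{equation}

We have $\varepsilon'(\xi)=-2\sin(\xi)\,(t_1+\chi(\xi))$, where $\chi$ is an even periodic $C^1$ function that is independent of $t_1$. By Sard's theorem, $-t_1$ is almost surely a regular value of $\chi$, and then $\varepsilon$ is a Morse function on the circle. In that case $E(\bxi):=\sum_j\varepsilon(\xi_j)$ has finitely many critical values, and $\varrho$ is continuous away from them. The density of $\varepsilon(\theta_1)$ lies in $L^p$ for all $p<2$, so Young's inequality gives $\varrho\in L^k$ for all $k<\infty$.

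Let $\pi_x$ be the law of a uniform point $\bxi\in\A$ conditioned on $E(\bxi)=x$, and put $\varrho_B(x):=\varrho(x)\pi_x(B)$. Since $n\geq2$, each pair $(\xi_j,E(\bxi))$ has a density. For $\varrho$-almost every $x$, the coordinates therefore have continuous distributions under $\pi_x$.

\subsection{Separated boxes}
Call closed boxes $B_1,\ldots,B_k\subset\A$ \emph{separated} if the $nk$ intervals that form their sides are pairwise disjoint. Constants may now depend on the boxes.

\begin{lemma}[Nondegeneracy]\label{hermite:lem}
Let $B_1,\ldots,B_k$ be separated, let $\bxi^i,\tilde\bxi{}^i\in B_i$, and put $d_i:=|\bxi^i-\tilde\bxi{}^i|_\infty$. Consider the variables $E(\bxi^i)$ for all $i$, together with $(E(\tilde\bxi{}^i)-E(\bxi^i))/d_i$ for those $i$ with $d_i\neq0$. Their covariance matrix is bounded below by a positive constant.
\end{lemma}

\begin{proof}
These variables are linear functionals $\ell_a(\varepsilon)$. Let $(u_a)$ be a unit vector. By Hermite interpolation, a polynomial in $\cos\xi$ of degree less than $2nk$ can be given prescribed values at all points $\xi^i_j$ and prescribed divided differences between $\xi^i_j$ and $\tilde\xi^i_j$. By compactness, its coefficients are uniformly bounded in terms of these data. We remove its constant Fourier term by subtracting a multiple of the square of the polynomial $\prod_{i,j}(\cos\xi-\cos\xi_j^i)(\cos\xi-\cos\tilde\xi_j^i)$.

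In this way we obtain $\phi=\sum_{1\leq r\leq4nk}2\phi_r\cos(r\xi)$ with $|\phi_r|\leq C$ and $\ell_a(\phi)=u_a$ for all $a$. (In each box, use a nonzero divided difference only in one coordinate attaining $d_i$.) For $\ell:=\sum_au_a\ell_a$, the Cauchy-Schwarz inequality gives
\[
1=\ell(\phi)^2\leq C\sum_{1\leq r\leq4nk}\sigma_r^2\,\ell(2\cos r\xi)^2\leq C\operatorname{Var}\ell(\varepsilon).\qedhere
\]
\end{proof}

\begin{proposition}[Separated Moments]\label{boxes:prp}
Let $B_1,\ldots,B_k$ be separated, let $g\in C_c(\R)$ and $0\leq f_i\in C_c^1(\R)$, and put $Y_i(x):=\sum_{\bxi_\mu\in B_i}f_i(D(E_\mu-x))$. Then $\mathbb E\prod_iY_i(x)^2\leq C$, and
\[
\int g(x)\prod_iY_i(x)\,dx\longrightarrow\int g(x)\prod_i\Bigl(\varrho_{B_i}(x)\int f_i\Bigr)dx\qquad\text{in probability}.
\]
\end{proposition}

\begin{proof}
Consider states $\mu_i,\mu_i'$ with roots in $B_i$ at distance $d_i$. By Lemma \ref{hermite:lem}, the energies of the distinct states among them have a joint density bounded by $C\prod_{d_i\neq0}d_i^{-1}$. The first claim follows by summation, using Eq.~\eqref{packing}.

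Fix a small $h>0$, and define $R$ as in Proposition \ref{moment:prp}, now with $x_\mu=E_\mu$ and with the sum restricted to $\bxi_{\mu_i}\in B_i$. Let $\eta:=h^{2/3}$. We split $\mathbb ER^2$ into three parts, and sum each with the aid of Eq.~\eqref{packing}.
\begin{itemize}
\item The terms with all $d_i\geq\eta$ contribute at most $C(h/\eta)^2$, by Lemmas \ref{cancel:lem} and \ref{hermite:lem}.
\item The terms with all $d_i>0$ and some $d_i<\eta$ contribute at most $C\eta$.
\item If some $d_i=0$, we bound the factor of each repeated state by $CD$. The two integration variables then lie within $Ch$ of each other, so these terms contribute at most $Ch$.
\end{itemize}
Thus $\limsup_m\mathbb ER^2\leq Ch^{2/3}$. By equidistribution, for fixed $h$,
\[
\frac1D\sum_{\bxi_\mu\in B_i}f_i^h(E_\mu-x)\longrightarrow\int f_i^h(y-x)\varrho_{B_i}(y)\,dy
\]
boundedly in $x$. As $h\to0$, the right-hand side tends to $\varrho_{B_i}(x)\int f_i$ in $L^k$. This proves the second claim.
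\end{proof}

\subsection{Proof of Theorem \ref{few:thm}}
Mark each level by its roots:
\[
\hat\Xi_x:=\sum_\mu\delta_{(\bxi_\mu,\,D(E_\mu-x))}\qquad\text{on }\overline\A\times\R .
\]
Let $\mathcal Q_m$ be the law of $(x,\hat\Xi_x)$ for given $\bt$, with $x$ uniform on $[-M,M]$. For every $\bt$,
\[
\int_\R\hat\Xi_x(B\times[-T,T])\,dx=\frac{2T}{D}\,\#\{\mu\mid\bxi_\mu\in B\}.
\]
Hence the laws $\mathcal Q_m$ lie in a fixed compact set, and under any limit no mark falls in a given closed null set. Let $(\bt,\mathcal Q)$ be a limit in law of $(\bt,\mathcal Q_m)$ along a subsequence.

We claim that, almost surely, the marks of two different points have no coordinate in common under $\mathcal Q$. The first $n$ power sums define an injective immersion of $\A$. On a compact set $\mathcal K\subset\A$ we therefore have $\operatorname{Var}(E(\bxi)-E(\bxi'))\geq c|\bxi-\bxi'|_\infty^2$. Let $Z_\eta\subset\mathcal K^2$ be the set where $\min_{j,l}|\xi_j-\xi_l'|<\eta$. The expected number of pairs of points in $\mathcal K\times[-T,T]$ with marks in $Z_\eta$ is at most
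\[
\frac C{D^2}\sum_{\substack{\mu\neq\mu'\\(\bxi_\mu,\bxi_{\mu'})\in Z_\eta}}\frac1{|\bxi_\mu-\bxi_{\mu'}|_\infty}.
\]
Split the sum at the distance $\sqrt\eta$. By Eq.~\eqref{packing} and equidistribution, its upper limit is $O(\sqrt\eta)$. The claim follows from Fatou's lemma, on letting $\eta\to0$ and exhausting $\A\times\R$.

The second moment bound in Proposition \ref{boxes:prp} provides uniform integrability. Almost surely, therefore, and for almost every $x$, the conditional expectation of $\prod_iY_i$ given $x$ under $\mathcal Q$ equals $\prod_i\bigl(\varrho_{B_i}(x)\int f_i\bigr)$. This holds simultaneously for all separated dyadic boxes and a countable determining family of test functions.

The subset of $\A^k$ on which all $nk$ coordinates are distinct is a countable union of products $B_1\times\cdots\times B_k$ of separated dyadic boxes, with disjoint interiors. It carries all $k$-tuples of distinct points by the claim, and it has full measure for $\pi_x^{\otimes k}$ by Subsection \ref{few-density}. Summing over these products, we find that the unmarked process has, given $x$, the factorial moment measures $\varrho(x)^kd\mathbf u$. It is thus Poisson with intensity $\varrho(x)$.

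The limit of the unmarked laws is hence the same function of $\bt$ for every subsequence. Joint convergence in law with $\bt$ then implies convergence in probability.\qed

\appendix

\section{Orthogonality of the Bethe functions}\label{appA}
We prove Lemma \ref{orth:lem} by showing that the eigenvalues $p_1(\mu)$ are pairwise distinct as functions of the five parameters. Set $a_+=a$ and the other four parameters equal to zero. Eq.~\eqref{BE} then decouples into $(2N+1)\xi+v_a(\xi)=2\pi i$, $i\in I_\mu$, whose solutions satisfy $\sin((N+1)\xi)=a\sin(N\xi)$. Hence $p_1(\mu)=2\sum_{i\in I_\mu}y_i(a)$, where $y_1,\ldots,y_N$ are the solutions of
\[
U_N(y)/U_{N-1}(y)=a
\]
and $U_N$ is the Chebyshev polynomial of the second kind.

The left-hand side is a rational function of degree $N$, so analytic continuation in $a$ permutes the $y_i$ transitively. Exactly one branch is unbounded as $a\to\infty$. A linear relation among the $y_i$ can be continued so that any chosen $y_i$ becomes this branch, which forces its coefficient to vanish. The $y_i$ are thus linearly independent, and the functions $p_1(\mu)$ are distinct.

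By analyticity, the numbers $p_1(\mu)$ are distinct on a dense subset of $(-1,1)^5$. There the $\psi_\mu$ are orthogonal because $H$ is self-adjoint, and by continuity they are orthogonal everywhere. They are nonzero and $D$ in number, so they form a basis.\qed

\section{Locality of the hierarchy}\label{appB}
We prove Proposition \ref{local:prp}. Extend $\psi_\mu$ to $\Z^n$ by Eq.~\eqref{psi}, so that
\begin{equation}\label{shift}
p_r(\mu)\psi_\mu(\lambda)=\sum_{1\leq j\leq n}\bigl(\psi_\mu(\lambda+re_j)+\psi_\mu(\lambda-re_j)\bigr).
\end{equation}
Suppose that $\lambda\in\Z^n$ violates one of the inequalities $\lambda_1\leq m$, $\lambda_{j+1}\leq\lambda_j$ or $0\leq\lambda_n$. Let $\lambda^{(0)},\ldots,\lambda^{(b)}=\lambda$ be the consecutive lattice points on the segment from the mirror image of $\lambda$ in that wall to $\lambda$. The invariance of the Bethe function under the integral-reflection operators \cite[Secs.~5.1, 9.4, 9.5]{DEZ} gives the straightening rule
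\begin{equation}\label{straighten}
\psi_\mu(\lambda)=\mathrm a\,\psi_\mu(\lambda^{(0)})+\mathrm b\sum_{\substack{0<i<b\\ i\text{ odd}}}\psi_\mu(\lambda^{(i)})+(\mathrm a-1)\sum_{\substack{0<i<b\\ i\text{ even}}}\psi_\mu(\lambda^{(i)}).
\end{equation}
Here $(\mathrm a,\mathrm b)$ equals $(-c_+,g_+)$, $(q,q-1)$ or $(-c_-,g_-)$ for the three types of wall, respectively. The rule extends to vanishing parameters by continuity. Every point on its right-hand side is strictly closer than $\lambda$ to a fixed point of the simplex $m>y_1>\cdots>y_n>0$. Repeated application, always to the first violated inequality, therefore terminates in $\Lambda_{n,m}$.

Let $\lambda\in\Lambda_{n,m}$, and straighten the terms of Eq.~\eqref{shift} with $\lambda_j=l$. Only the entries lying in $[l-r,l+r]$ are ever changed, and they remain in this interval. The coefficients depend only on those entries, and not on $\mu$. Hence $Q_r=\sum_lQ_{r,l}$, where $Q_{r,l}$ acts on the sites within distance $r$ of $l$, and $(Q_{r,l}f)(\lambda)=0$ if the site $l$ is empty in $\lambda$. When $r\leq l\leq m-r$ the boundary walls are not used, so $Q_{r,l}$ is the translate of an operator depending only on $q$ and $r$.

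For an operator $A$, let $A_X$ be its compression to the states that are empty outside $X$, tensored with the identity outside $X$. Note that $(Q_r)_\emptyset=0$. Define
\[
\Phi_r([i,j]):=(Q_r)_{[i,j]}-(Q_r)_{[i+1,j]}-(Q_r)_{[i,j-1]}+(Q_r)_{[i+1,j-1]} .
\]
The sum over $0\leq i\leq j\leq m$ telescopes to $Q_r$. For $i<j$, a term $Q_{r,l}$ cancels from this combination unless it acts on both $i$ and $j$, which proves (i). By Lemma \ref{orth:lem}, the operator $Q_r$ is self-adjoint with norm at most $2n$ on the $n$-particle space. Thus $\pm(Q_r)_X\leq2\mathcal N_X$, which proves (ii). Finally, only the terms $Q_{r,l}$ with $l\in X$ contribute to $(Q_r)_X$, which proves (iii).\qed

\end{document}
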